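\documentclass[11pt,a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}\newcommand{\cM}{\mathcal M}
\newcommand{\id}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Winding numbers of chiral random operators]{Winding numbers of chiral
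random operators\\ with applications to delocalisation\\ at the band centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove absence of localisation at energy zero for chiral random operators on
$\Z^d$, $d\ge2$, as predicted for $d=2$ by Gade and Wegner. At weak disorder this
holds whenever the clean operator has a non-integer mean winding number, for
example on the honeycomb lattice throughout its semimetallic range of
parameters. For independent, identically distributed bonds on the hypercubic and
honeycomb lattices, including the random flux model, it holds at every disorder
strength. In all these cases the Green function on large tori obeys a power-law
lower bound with a probability that does not depend on the size, and
fractional-moment bounds fail. In two dimensions, exponential dynamical
localisation fails in every neighbourhood of zero. The proofs rest on a locality
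estimate for the winding number, which forces this number to be an integer if
the operator is localised.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the random operator
$H=\left(\begin{smallmatrix}0&D^*\\ D&0\end{smallmatrix}\right)$ on $\Z^d$, $d\ge2$,
where $D$ has finite range and independent, identically distributed columns.
Such \emph{chiral} operators describe a particle on a bipartite lattice with
random bonds or random magnetic fluxes. Our aim is to show that they are not
localised at the band centre $E=0$. The results are stated in
Sections~\ref{s:weak} and~\ref{s:sym}.

In two dimensions one usually expects that any disorder localises all states.
For the Anderson model with uniformly distributed potential, pure point spectrum
has recently been announced in \cite{OA}. Gade and Wegner \cite{GW,Ga} found by a
non-rigorous renormalisation argument that chiral operators should be an
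exception. Their work and its successors \cite{MW,Fu,MDH,KOPM} lead to two
predictions: \; (i)~the band centre of a gapless chiral operator stays
delocalised under weak chiral disorder, so that there is a delocalised
\emph{phase} and not only a critical point; \; (ii)~if all bonds have the same
law, as in the random flux model, it is delocalised however strong the disorder.

We prove (i) in Theorem~\ref{t:weak} for clean operators with a non-integer mean
winding number, and (ii) in Theorem~\ref{t:sym} for the hypercubic and honeycomb
lattices. By delocalisation we mean a power-law lower bound on the Green function
in finite volume, the failure of fractional-moment bounds and, for $d=2$, the
failure of exponential dynamical localisation. We do not obtain the conductivity
or the singularity of the density of states predicted in \cite{Ga}.

We know of no earlier proof of (i) or (ii) for $d\ge2$. Zero energy has been
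analysed on chains and strips \cite{Dy,GS,Sh}, and localisation near spectral
edges is known for certain random hopping and random flux models \cite{KN,KNNN}.
Topological proofs of delocalisation, for quantum Hall systems \cite{GKS} and for
chiral operators in odd dimensions \cite{PS}, use a strong invariant. They show
that localisation fails somewhere between two insulators with different
invariants. A two-dimensional chiral operator has no such invariant. It has
\emph{weak} winding numbers, which in the index theory of \cite{SS} are real
numbers. That localisation should make them integers was argued in the physics
paper \cite{CH}.

Our main tool is a proof of this quantisation, given in two forms in
Section~\ref{s:quant}. Spatial decay alone does not imply it, see
Remark~\ref{r:stack}. What is needed is that local quantities hardly depend on
distant disorder. We take this idea from Dietlein, Gebert and M\"uller
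\cite{DGM}. They show that a distant perturbation changes $f(H)$ very little,
even if $f$ jumps, because the change contains two resolvents which both have to
cover the distance. They conclude that an integer-valued trace, the spectral
shift function, is determined locally. We apply this reasoning to the flux
through a cross-section of a torus. Under localisation the flux is an integer
determined by the disorder near the cross-section. It is also the same for all
cross-sections. Hence it is independent of itself, and so not random.

Several other ingredients have precedents. The flux of a unitary is Kitaev's
flow \cite[App.~C]{Ki}. The winding number as the slope of a convex function,
with integer slopes in the phases of exponential decay, is familiar from periodic
dimer models \cite{KOS}; dimers were linked to the present problem in \cite{MDH}.
The use of a symmetry in law goes back to the parity effect of \cite{MW,BMSA} and
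to \cite{FHEA}. The rigidity behind our argument resembles that of cocycles over
multi-dimensional shifts \cite{Sc}.

Two steps may be useful elsewhere. Lemma~\ref{l:det} bounds the determinant of a
weakly disordered non-self-adjoint matrix from below without estimating its least
singular value. The proof of Theorem~\ref{t:2d} replaces the Wegner estimate,
which is expected to be false here, by integrability of $\log|E|$ against the
density of states.

\section{The model}

Let $d\ge2$ and $N\ge1$. On $\ell^2(\Z^d;\C^N)\oplus\ell^2(\Z^d;\C^N)$ we study
\begin{equation}\label{H}
 H:=\begin{pmatrix}0&D^*\\ D&0\end{pmatrix},\qquad
 D(y+\delta,y):=t_\delta(y)\quad (y,\delta\in\Z^d),
\end{equation}
with random complex $N\times N$ matrices $t_\delta(y)$. We write $|\cdot|$ for the
supremum norm on $\Z^d$ and for the Hilbert--Schmidt norm of a matrix entry
$A(x,y)$, and $\langle x\rangle:=1+|x|$. The operator, trace and Hilbert--Schmidt
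norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. The following two
assumptions are always in force.
\begin{description}
\item[(K)] There are $r,t_{\max}<\infty$ with $|t_\delta(y)|\le t_{\max}$, and
$t_\delta(y)=0$ for $|\delta|>r$.
\item[(I)] The families $(t_\delta(y))_\delta$, $y\in\Z^d$, are independent and
identically distributed.
\end{description}

The trace per unit cell is $\cT(A):=\E[\tr A(0,0)]$. In both applications we
shall verify
\begin{equation}\label{log}
 \inf_{\eta>0}\cT\big(\log(H^2+\eta^2)\big)>-\infty .
\end{equation}
This implies $\ker H=\{0\}$ almost surely. The blocks $D^*D$ and $DD^*$ of $H^2$
contribute equally to \eqref{log}, by cyclicity of $\cT$. We let
$G_\eta:=D^*(DD^*+\eta^2)^{-1}$, which is the upper right block of
$(H-i\eta)^{-1}$.

\begin{definition}[Localisation at the band centre]\leavevmode
\begin{description}
\item[(FM)] A \emph{fractional-moment bound} holds if, for some $0<s\le1$,
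\[
 \liminf_{\eta\downarrow0}\sum_{x\in\Z^d}\langle x\rangle^{2d}\,
 \E\big[|G_\eta(x,0)|^s\big]<\infty .
\]
\item[(DL)] \emph{Exponential dynamical localisation} holds if there are
$E_0,C,\mu>0$ such that $\E[|f(H)(x,y)|]\le Ce^{-\mu|x-y|}$ for all $x,y$ and all
Borel functions $f$ with $|f|\le\id_{[-E_0,E_0]}$.
\end{description}
\end{definition}

\begin{remark}
Both conditions are implied by the customary ones \cite{AW}. Exponential decay of
fractional moments at $E=0$ implies (FM), and exponential decay of the averaged
eigenfunction correlator near $E=0$ implies (DL). Note that (FM) asks nothing of
the diagonal blocks of the resolvent, which carry the density of states.
\end{remark}

Our finite volumes are the tori $\T_M:=\prod_{j=1}^d\Z/M_j\Z$ with
\[
 M\in\cM_L:=\{M\in\Z^d:\ M_1=L,\ L\le M_j\le2L\text{ for }j\ge2\}.
\]
We take independent families $(t_\delta(y))_\delta$, $y\in\T_M$, and an independent
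\emph{twist} $\theta$, uniformly distributed in $[0,2\pi)^d$, and set
\[
 D_M(y+\delta,y):=e^{i\sum_j\theta_j\delta_j/M_j}\,t_\delta(y),\qquad G_M:=D_M^{-1}.
\]
The symbols $\PP$ and $\E$ include the twist. The size of the zero-energy Green
function at macroscopic distances is measured by
\begin{equation}\label{Gamma}
 \Gamma_M:=\frac1{L^2}\sum_{x,y\in\T_M:\ |x-y|\ge L/20}|G_M(x,y)|^2,
\end{equation}
with $\Gamma_M:=\infty$ if $D_M$ is singular. The \emph{flux} in the first
direction is
\begin{equation}\label{W}
 W_M:=\frac1L\sum_{y,\delta}\delta_1\,q_M(y,\delta),\qquad
 q_M(y,\delta):=\tr\big(G_M(y,y+\delta)D_M(y+\delta,y)\big).
\end{equation}
A gauge transformation, that is, conjugation by a function of modulus one, leaves
$\Gamma_M$, $q_M$ and $\det D_M$ unchanged. It can move the twist onto the bonds
crossing any $d$ prescribed hyperplanes, one for each direction. In particular,
$\theta$ matters only modulo $2\pi$.

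\section{Results}

The two applications below are deduced from the three theorems of the first
subsection.

\subsection{Locality and quantisation of the flux}\label{s:quant}

The first theorem is deterministic. In it and in Theorem~\ref{t:quant}, the
constants depend only on $d,N,r$ and $t_{\max}$.

\begin{theorem}\label{t:loc}
There are $C,L_0,\gamma_0>0$ such that the following holds for $L\ge L_0$.
\begin{enumerate}
\item Let $D_M$ and $D'_{M'}$ be invertible realisations with $M,M'\in\cM_L$ and
arbitrary twists. Let $Q$ be a box with sides at most $L/4$. Suppose that both tori
contain a copy of the $L/8$-neighbourhood of $Q$, and that the matrices
$t_\delta(y)$ agree for $y$ in these copies. Then, whenever $|c(y,\delta)|\le1$,
\begin{equation}\label{loc}
 \frac1L\Big|\sum_{y\in Q}\sum_\delta c(y,\delta)
 \big(q_M(y,\delta)-q'_{M'}(y,\delta)\big)\Big|
 \le C\,(\Gamma_M\Gamma'_{M'})^{1/2}.
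\end{equation}
\item If $\Gamma_M\le\gamma_0$, there is an integer $n_M$ with
$|W_M-n_M|\le C\Gamma_M\le1/4$. As $\theta_1$ increases by $2\pi$, the determinant
of $D_M$ does not vanish and winds $n_M$ times around the origin.
\end{enumerate}
\end{theorem}

\noindent
Together with independence this gives

\begin{theorem}\label{t:quant}
There is $\gamma_1\in(0,\gamma_0]$ such that the following holds for
$0<\gamma\le\gamma_1$ and $L\ge L_0$.
\begin{enumerate}
\item If $M\in\cM_L$ satisfies
\begin{equation}\label{small}
 \PP[\Gamma_M\ge\gamma]\le\frac1{7d},
\end{equation}
then there is a non-random integer $\bar n(M)$ with
\begin{equation}\label{nonrandom}
 \PP\big[\Gamma_M<\gamma,\ n_M=\bar n(M)\big]\ge1-\frac3{7d}.
\end{equation}
\item If \eqref{small} holds for all $M\in\cM_L$, then $\bar n$ is affine in each
of the variables $M_2,\dots,M_d$.
\end{enumerate}
\end{theorem}

In two dimensions there is a counterpart in infinite volume which makes no
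assumption on the Green function. Under \eqref{log} the polar decomposition
$D=U(D^*D)^{1/2}$ has a unitary factor $U$, the lower left block of $\sgn(H)$.

\begin{theorem}\label{t:2d}
Let $d=2$ and assume \eqref{log} and \textup{(DL)}. Then the weak winding numbers
\begin{equation}\label{nu}
 \nu_j:=\sum_{x\in\Z^2}x_j\,\E\big[|U(x,0)|^2\big],\qquad j=1,2,
\end{equation}
are given by absolutely convergent sums and are integers.
\end{theorem}

\begin{remark}\label{r:stack}
Ergodicity cannot replace (I). Let $D$ act on each horizontal line, independently,
as the right shift with probability $\alpha$ and as the identity otherwise. Then
$H^2=1$, but $\nu_1=\alpha$.
\end{remark}

\subsection{Application 1: A delocalised phase at weak disorder}\label{s:weak}

Here we perturb a periodic operator.
\begin{description}
\item[(W1)] $t_\delta(y)=t^0_\delta+\lambda\sum_{k=1}^m\omega_{y,k}\,b_{\delta,k}$,
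where $0<\lambda\le1$ and $t^0_\delta,b_{\delta,k}$ are fixed matrices. The
$\omega_{y,k}$ are independent real random variables with a common bounded density
supported in $[-1,1]$.
\item[(W2)] Let $P(z):=\det\sum_\delta t^0_\delta\,z_1^{\delta_1}\cdots z_d^{\delta_d}$.
For almost every $(z_2,\dots,z_d)$ in the unit torus, $z_1\mapsto P(z)$ has no zero
on the unit circle.
\end{description}
We write $\nu^0$ for the winding number of $z_1\mapsto P(z)$ along the unit circle,
averaged over $(z_2,\dots,z_d)$.

\begin{theorem}\label{t:weak}
Assume \textup{(W1)}, \textup{(W2)} and $\nu^0\notin\Z$. Then there are
$\lambda_0,\gamma,L_1>0$ such that the following holds for every
$0<\lambda\le\lambda_0$.
\begin{enumerate}
\item For every $L\ge L_1$ there is $M\in\cM_L$ such that $D_M$ is almost surely
invertible and
\begin{equation}\label{large}
 \PP[\Gamma_M\ge\gamma]>\frac1{7d}.
\end{equation}
\item \textup{(FM)} fails.
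\item If $d=2$, then \textup{(DL)} fails.
\end{enumerate}
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item The honeycomb lattice with mean hopping amplitudes $\tau_0,\tau_1,\tau_2>0$
has $P(z)=\tau_0+\tau_1z_1+\tau_2z_2$. The winding number is $1$ if
$\tau_1>|\tau_0+\tau_2z_2|$ and $0$ if the reverse inequality holds. If the $\tau_j$
are the sides of a non-degenerate triangle, then $\pi\nu^0$ is the angle opposite
$\tau_1$, and the theorem applies. If one amplitude exceeds the sum of the others,
$H$ has a gap at zero for small $\lambda$. The weak-disorder behaviour is thus
decided for all amplitudes off the boundary between these two open sets.
\item For $d=2$, the event in \eqref{large} says that the root mean square of
$G_M(x,y)$ over distant pairs is at least of order $1/L$. This is the order of the
Green function of the clean honeycomb lattice.
\item The theorem covers the Hatano--Nelson model \cite{HN} with a real random
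potential, imaginary vector potential $g>0$ and complex energy $\zeta$. There
$P(z)=e^gz_1+e^{-g}z_1^{-1}+\sum_{j\ge2}(z_j+z_j^{-1})-\zeta$, and $0<\nu^0<1$ for
a non-empty open set of $\zeta$.
\item We do not know whether (iii) holds for $d\ge3$. The theorem says nothing
about gapless operators whose mean winding numbers are all integers.
\end{enumerate}
\end{remarks}

\subsection{Application 2: Random hopping and random flux}\label{s:sym}

A symmetry of the law can take the place of weak disorder.
\begin{description}
\item[(S1)] $N=1$, and $t_\delta(y)=0$ unless $\delta$ lies in a finite non-empty
set $\Delta\subset\Z^d$. The remaining $t_\delta(y)$ are independent copies of a
bounded complex random variable $t$ with
$\inf_{c\in\C}\E[\log|t-c|]>-\infty$.
\item[(S2)] Some map $\delta\mapsto A\delta+b$, with $A\in GL_d(\Z)$ and
$b\in\Z^d$, preserves $\Delta$ and has a unique fixed point $\nu^*\in\R^d$.
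Moreover, $\nu^*\notin\Z^d$.
\end{description}
The vector $\nu^*$ is rational. We call $L$ \emph{admissible} if it is coprime to
the least common denominator of its entries.

\begin{theorem}\label{t:sym}
Assume \textup{(S1)} and \textup{(S2)}. Then there is $\gamma>0$ such that, for all
large admissible $L$ and $M=(L,\dots,L)$, the matrix $D_M$ is almost surely
invertible and \eqref{large} holds. Furthermore \textup{(FM)} fails, and so does
\textup{(DL)} if $d=2$.
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}
\item For nearest-neighbour hopping on the hypercubic lattice, let $D$ map the even
sites to the odd sites. Identify the odd with the even sites by $x\mapsto x-e_1$,
and the even sublattice with $\Z^d$ by choosing a basis. In the original
coordinates $\Delta=\{\pm e_j-e_1\}$. It is preserved by
$\delta\mapsto-\delta-2e_1$, whose fixed point $-e_1$ is not an even site. So (S2)
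holds in every dimension, and odd $L$ are admissible.
\item For the honeycomb lattice $\Delta=\{0,e_1,e_2\}$. The affine map which
permutes these points cyclically has $\nu^*=(1/3,1/3)$.
\item The condition on $t$ holds if $t$ has a bounded density on an interval, a
circle or a disc. The uniform law on the unit circle gives the random flux model on
the square lattice, with independent uniform fluxes through the plaquettes.
\end{enumerate}
\end{remarks}

\section{Proofs of the results in Section \ref{s:quant}}

The value of $C$ may change from line to line, and $L_0$ is a large multiple of
$\max\{r,1\}$.

\subsection{Proof of Theorem \ref{t:loc}}

We drop the subscripts $M$ and $M'$.

\textsc{Part (i).} After gauge transformations, no phases are left near the two
copies, so the columns of $D$ and $D'$ agree there. Let $0\le\varphi\le1$ equal $1$
within distance $L/16$ of $Q$, vanish beyond distance $L/10$, and have Lipschitz
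constant $30/L$. We regard multiplication by $\varphi$ as a map from the second
torus to the first. The operator $B:=\varphi D'-D\varphi$ has the entries
$(\varphi(x)-\varphi(y))D(x,y)$. Hence $\|B\|\le C/L$ and $B=\id_ZB\id_Z$, where the
set $Z$ has distance at least $L/20$ from the $r$-neighbourhood $Q_r$ of $Q$. From
$G\varphi-\varphi G'=GBG'$ we get
\[
 \|\id_{Q_r}(G-G')\id_{Q_r}\|_1
 \le\|\id_{Q_r}G\id_Z\|_2\,\|B\|\,\|\id_ZG'\id_{Q_r}\|_2
 \le CL\,(\Gamma\Gamma')^{1/2}.
\]
The sum in \eqref{loc} is $\Tr((G-G')J)$ with
$J(y+\delta,y):=\id_Q(y)c(y,\delta)D(y+\delta,y)$. Since $J=\id_{Q_r}J\id_{Q_r}$ and
$\|J\|\le C$, the claim follows.

\textsc{Part (ii).} The \emph{cut} $s$ is the hyperplane $x_1=s-1/2$. Let $J_s$
have the entry $D(y+\delta,y)$ if the step from $y$ to $y+\delta$ crosses this cut
to the right, $-D(y+\delta,y)$ if it crosses to the left, and $0$ otherwise. If
$\chi$ is the indicator function of the slab $s\le x_1<s'$, then
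$[\chi,D]=J_s-J_{s'}$. As $\Tr(G[\chi,D])=0$, the trace $\Tr(GJ_s)$ does not depend
on $s$. Summation over $s$ gives
\begin{equation}\label{cut}
 W=\Tr(GJ_s)\qquad\text{for every }s.
\end{equation}

Let $s,s'$ have distance at least $L/4$ on the circle, and let $S,S'$ be the
indicator functions of the $r$-neighbourhoods of the two cuts. The operator
$G\chi D=\chi+GJ_s-GJ_{s'}$ is idempotent. Therefore its compression
$\Pi:=SG\chi DS=S\chi+SGJ_s$ to the range of $S$ satisfies
\[
 \Pi^2-\Pi=SGJ_{s'}GJ_s,\qquad
 \|\Pi^2-\Pi\|_1\le C\big(\|SGS'\|_2^2+\|S'GS\|_2^2\big).
\]
The average of the right-hand side over all such pairs $(s,s')$ is at most
$C\Gamma$. We fix a pair with $\|\Pi^2-\Pi\|_1\le C\Gamma$, and choose $\gamma_0$ so
that $C\gamma_0\le1/8$. Let $\alpha_i$ be the eigenvalues of $\Pi$. By
Lemma~\ref{l:idem} none has real part $1/2$, and
\[
 n:=\#\{i:\re\alpha_i>1/2\}-\Tr(S\chi)
\]
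obeys $|W-n|\le2C\Gamma$.

Up to a gauge transformation, increasing $\theta_1$ by $\vartheta$ replaces $D$ by
$D_z:=D+(z-1)J_sz^{-\chi}$ with $z=e^{i\vartheta}$. Since $z^\chi=1+(z-1)\chi$,
\[
 \frac{\det D_z}{\det D}=z^{-\Tr(S\chi)}\det\big(1+(z-1)\Pi\big)
 =z^{-\Tr(S\chi)}\prod_i(1-\alpha_i+z\alpha_i).
\]
No factor vanishes for $|z|=1$. The $i$th factor winds once if $\re\alpha_i>1/2$
and not at all otherwise. \qed

\subsection{Proof of Theorem \ref{t:quant}}

\textsc{Part (i).} Take two independent realisations $D,D'$ on $\T_M$. Let $D''$
have the matrices $t_\delta(y)$ of $D$ for $0\le y_1<L/2$, those of $D'$ for the
other $y$, and the twist of $D$. All three have the same law. So with probability
at least $1-3/(7d)$ we have $\Gamma,\Gamma',\Gamma''<\gamma$. We work on this event.

Averaging \eqref{cut} over $L/5\le s\le3L/10$ gives
$W=L^{-1}\sum c(y,\delta)q(y,\delta)$, where $|c|\le C$ and $y$ is within distance
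$r$ of these cuts. We split this range of $y$ into a bounded number of boxes with
sides at most $L/4$. Their $L/8$-neighbourhoods lie in $\{0\le y_1<L/2\}$. Thus
Theorem~\ref{t:loc}(i) yields $|W-W''|\le C\gamma$. Cuts in the other half yield
$|W'-W''|\le C\gamma$. If $\gamma_1$ is small, Theorem~\ref{t:loc}(ii) forces
$n=n'$. With $\pi_k:=\PP[\Gamma<\gamma,\,n=k]$ we conclude that
\[
 \max_k\pi_k\ge\sum_k\pi_k^2\ge1-\frac3{7d}.
\]

\textsc{Part (ii).} Let $j\ge2$ and $M,M+2e_j\in\cM_L$. Start from a realisation on
$\T_{M+2e_j}$. Delete the layer $y_j=0$, or the layer $y_j=\lfloor M_j/2\rfloor$, or
both, and close the gaps. Together with the original this gives four realisations
$D^{\alpha\beta}$, $\alpha,\beta\in\{0,1\}$, where $\alpha=1$ means that the first
layer is present and $\beta=1$ that the second is. Each has the correct law on its
torus. Since $12/(7d)<1$, the events in \eqref{nonrandom} occur for all four with
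positive probability.

Split the sum \eqref{W} as $W^{\alpha\beta}=X^{\alpha\beta}+Y^{\alpha\beta}$. Here
$X$ collects the sites $y$ which, in the original torus, are nearer to the first
layer than to the second. Their $L/8$-neighbourhood does not meet the second layer.
Splitting into boxes as before, we get $|X^{\alpha1}-X^{\alpha0}|\le C\gamma$.
Likewise $|Y^{1\beta}-Y^{0\beta}|\le C\gamma$. Hence
$|W^{11}-W^{10}-W^{01}+W^{00}|\le C\gamma$. For small $\gamma_1$ the integer
$\bar n(M+2e_j)-2\bar n(M+e_j)+\bar n(M)$ must therefore vanish. \qed

\subsection{Proof of Theorem \ref{t:2d}}

It suffices to treat $\nu:=\nu_1$. Let $\ell$ be a large integer, and put
\[
 \eta:=e^{-\mu\ell/4},\qquad
 f_\eta(E):=\frac2\pi\arctan\frac E\eta=\frac1\pi\int_{|v|>\eta}\frac{dv}{E-iv},
\]
where the integral is symmetric at infinity; compare \cite{AG,DGM}. Let $U_\eta$ be
the lower left block of $f_\eta(H)$. We have
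$|\sgn(E)-f_\eta(E)|\le\min\{1,\eta/|E|\}$, and the sum of this bound over $\ell$ is
at most $C(1+\log_+(1/|E|))$. By \eqref{log}, the numbers
$N_\ell:=\cT(|\sgn-f_\eta|(H))$ are summable. As $\sum1/(\ell\log\ell)$ diverges,
\begin{equation}\label{subseq}
 N_\ell\,\ell\log\ell\to0\qquad\text{along a subsequence.}
\end{equation}
All limits below are taken along this subsequence.

\textsc{Step 1: Decay.} A function with $K$ bounded derivatives on an interval
containing the spectrum is uniformly approximated within $O(n^{-K})$ by polynomials
of degree $n$. Since $H$ has finite range, the kernel of such a function of $H$ is
$O(\langle x-y\rangle^{-K})$. We split each of the functions below with a fixed
smooth cutoff that equals $1$ near $0$ and is supported in $[-E_0,E_0]$, and use
(DL) for the inner part. For every $K$ this gives
\begin{align}
 \E\big[|U(x,y)|+|U_\eta(x,y)|\big]&\le C_K\langle x-y\rangle^{-K},\label{d1}\\
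 \E\big[|(U-U_\eta)(x,y)|\big]&\le Ce^{-\mu|x-y|}
   +C_K\,\eta\,\langle x-y\rangle^{-K},\label{d2}\\
 \E\big[|(H-iv)^{-1}(x,y)|^2\big]&\le \frac C{v^2}\,e^{-\mu|x-y|}
   +\frac{C_K}{1+v^2}\,\langle x-y\rangle^{-K}.\label{d3}
\end{align}
In particular \eqref{nu} converges absolutely.

\textsc{Step 2: Locality in the disorder.} Fix $x,y$ with $|x-y|\le\ell/2$. Let
$H'$ arise from $H$ by resampling the disorder outside the square of radius $\ell$
about $y$. If $\varphi$ is the indicator function of the concentric square of radius
$\ell-r$, the resolvents $R,R'$ at $iv$ satisfy
$(R-R')(x,y)=(R[\varphi,H]R')(x,y)$. Both resolvents on the right cover a distance
of at least $\ell/3$. The Cauchy--Schwarz inequality, \eqref{d3} and integration
over $|v|>\eta$ give
\[
 \E\big[|(U_\eta-U'_\eta)(x,y)|\big]
 \le C_K\,\ell\,\big(\eta^{-1}e^{-\mu\ell/3}+\ell^{-K}\big).
\]
Let $p(x,y):=|U(x,y)|^2$. For $|x-y|\le\ell/2$, let $p_\ell(x,y)$ be the conditional
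expectation of $|U_\eta(x,y)|^2$ given the disorder within distance $\ell$ of $y$.
Otherwise let $p_\ell(x,y):=0$. We have shown that, for every $K$,
\begin{equation}\label{d4}
 \E\Big[\big||U_\eta(x,y)|^2-p_\ell(x,y)\big|\Big]\le C_K\ell^{-K}
 \qquad\text{if }|x-y|\le\ell/2.
\end{equation}

\textsc{Step 3: The flux through a segment.} Let $\chi$ be the indicator function of
a half-plane bounded by a horizontal or vertical line. Let $B$ be a strip
perpendicular to that line, of width at most $9\ell$, and let $\beta(x,y)$ be either
$\id_B(x)$ or $\id_B(y)$. We claim that
\begin{equation}\label{segment}
 \E\Big[\Big|\sum_{x,y}(p-p_\ell)(x,y)\,\beta(x,y)
 \big(\chi(x)-\chi(y)\big)\Big|\Big]\to0 .
\end{equation}
By \eqref{d1} and \eqref{d4} we may replace $p_\ell(x,y)$ by $|U_\eta(x,y)|^2$. We
consider the pairs with $\chi(x)=1$ and $\chi(y)=0$; the opposite pairs are treated
alike.

Let $\rho:=(4/\mu)\log\ell$, and let $T$ be the set of sites within distance $\rho$
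of both the line and $B$. Then $|T|\le C\ell\log\ell$. A contributing pair outside
$T\times T$ has $|x-y|>\rho$, and there are at most $C\ell n^2$ contributing pairs
at distance $n$. By \eqref{d2}, the pairs outside $T\times T$ give at most
$C\ell(e^{-\mu\rho/2}+\eta)\to0$. The sum over the pairs in $T\times T$ has the form
$\|\id_{T_1}U\id_{T_2}\|_2^2-\|\id_{T_1}U_\eta\id_{T_2}\|_2^2$ with
$T_1,T_2\subset T$. As $U$ and $U_\eta$ are contractions, its modulus is at most
\[
 2\|\id_T(U-U_\eta)\id_T\|_1\le2\Tr\big(\id_T\,|\sgn-f_\eta|(H)\,\id_T\big).
\]
The expectation of the right-hand side is $2|T|N_\ell$, which tends to zero by
\eqref{subseq}. This proves \eqref{segment}.

\textsc{Step 4: The flux around a cylinder is not random.} Let
$M\in\{16\ell,16\ell+1\}$, and put independent disorder on $\Z\times(\Z/M\Z)$. Split
the circle into arcs $I_1,I_2$ of lengths $8\ell$ and $M-8\ell$, and set
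$S_i:=\Z\times I_i$. For $i=1,2$, unroll the $2\ell$-neighbourhood of $S_i$ into
$\Z^2$ and fill the rest of the plane with new independent disorder. This gives two
planar realisations, each with the correct law. Let $U^{(i)}$ and $p^{(i)}$ belong
to them. With $\chi_s:=\id_{\{x_1\ge s\}}$ define
\[
 \Phi_s:=\sum_{i=1}^2\sum_{x,y\in\Z^2}p^{(i)}(x,y)\,\id_{S_i}(y)
 \big(\chi_s(x)-\chi_s(y)\big).
\]
Then $\E[\Phi_s]=M\nu$. Define $\Psi_s$ in the same way with $p_\ell^{(i)}$ in place
of $p^{(i)}$. By \eqref{segment}, $\E[|\Phi_s-\Psi_s|]\to0$.

Let $B:=\{0\le x_1<4\ell\}$. Unitarity gives $\sum_xp(x,y)=\sum_yp(x,y)=N$, and
hence $\sum_{x,y}p^{(i)}(x,y)(\id_{B\cap S_i}(x)-\id_{B\cap S_i}(y))=0$. Therefore
\[
 \Phi_0-\Phi_{4\ell}=\sum_{i=1}^2\sum_{x,y}p^{(i)}(x,y)\,\id_B(x)
 \big(\id_{S_i}(y)-\id_{S_i}(x)\big).
\]
Each $\id_{S_i}$ is a difference of indicator functions of half-planes. So by
\eqref{segment} we may replace $p^{(i)}$ by $p^{(i)}_\ell$, with an error that
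vanishes in $L^1$. On the pairs which then contribute, $p^{(1)}_\ell$ and
$p^{(2)}_\ell$ are the same function of the disorder on the cylinder. The two terms
cancel because $\id_{S_1}+\id_{S_2}=1$ there. Thus
$\E[|\Psi_0-\Psi_{4\ell}|]\to0$. But $\Psi_0$ and $\Psi_{4\ell}$ are independent and
have the same law. Jensen's inequality gives $\E[|\Psi_0-\E[\Psi_0]|]\to0$, whence
\begin{equation}\label{conc}
 \E\big[|\Phi_0-M\nu|\big]\to0 .
\end{equation}

\textsc{Step 5: The flux is nearly an integer.} Write $\chi:=\chi_0$ and
$Y:=U^*\chi U-\chi=U^*[\chi,U]$. Then $\chi+Y$ is a projection,
$\tr Y(y,y)=\sum_xp(x,y)(\chi(x)-\chi(y))$, and by \eqref{d1}
\begin{equation}\label{Ydecay}
 \E\big[|Y(x,y)|^2\big]\le C_K\big(1+|x-y|+|y_1|\big)^{-K}.
\end{equation}
Define a finite-rank operator $\widetilde Y$ on the cylinder as follows. If
$y\in S_i$, $|y_1|\le\ell$ and $|x-y|\le\ell$, let
$\widetilde Y(x,y):=Y^{(i)}(x,y)$. All other entries vanish. Then
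$\Tr\widetilde Y-\Phi_0\to0$ in $L^1$. Let $\Pi:=\chi+\widetilde Y$, restricted to
$|x_1|\le2\ell$.

For $y\in S_i$ we compare the column $y$ of $\Pi^2-\Pi$ with that of
$(\chi+Y^{(i)})^2-(\chi+Y^{(i)})=0$. By \eqref{Ydecay}, the truncation errors, summed
over all entries, vanish in $L^1$. The trace norm is at most $C$ times the sum of the
norms of the entries, so
\[
 \E\big[\|\Pi^2-\Pi\|_1\big]\le o(1)+C\sum_{i\ne k}\ \sum_{y\in S_i,\,z\in S_k,\,x}
 \E\Big[\big|(Y^{(k)}-Y^{(i)})(x,z)\big|\,\big|Y^{(i)}(z,y)\big|\Big],
\]
where $|x-z|,|z-y|\le\ell$. Here $y$ and $z$ lie on opposite sides of one of the two
lines that separate $S_1$ from $S_2$. Measure $x,y,z$ from the point where that line
meets the cut $0$. By \eqref{Ydecay} and the Cauchy--Schwarz inequality, the terms
have a summable bound independent of $\ell$. Each term tends to zero. Indeed,
$Y(x,z)$ is a bounded measurable function of the disorder, hence an $L^1$-limit of
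functions of finitely many sites, and the two realisations agree on a growing
neighbourhood of that point. Dominated convergence gives
$\E[\|\Pi^2-\Pi\|_1]\to0$. By Lemma~\ref{l:idem}, $\E[\dist(\Phi_0,\Z)]\to0$.

Together with \eqref{conc} this shows $\dist(M\nu,\Z)\to0$ for both $M=16\ell$ and
$M=16\ell+1$. Taking the difference, we find $\nu\in\Z$. \qed

\section{Proofs of the results in Section \ref{s:weak}}

For $a\in\C$, let $D(a)$ and $D_M(a)$ arise from $D$ and $D_M$ by multiplying
$t_\delta(y)$ by $e^{a\delta_1}$. For real $a$ and $\eta>0$, polynomial approximation
of the logarithm shows, in any of our models, that
\begin{equation}\label{Feta}
 F_\eta(a):=\tfrac12\cT\big(\log(D(a)^*D(a)+\eta^2)\big)
 =\lim_{L\to\infty}\frac{\E\big[\log\det(D_M(a)^*D_M(a)+\eta^2)\big]}{2|\T_M|}.
\end{equation}
For the clean operator we set
\[
 F(a):=\int_{[0,2\pi]^d}\frac{dk}{(2\pi)^d}\,
 \log\big|P(e^{a+ik_1},e^{ik_2},\dots,e^{ik_d})\big|.
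\]
This is finite, since $P$ is a non-zero Laurent polynomial. By Jensen's formula, the
mean over $k_1$ is convex and piecewise affine in $a$, and its slope is the winding
number, which is bounded by $rN$. So (W2) and dominated convergence show that $F$ is
differentiable at $0$ with $F'(0)=\nu^0$.

\begin{lemma}\label{l:det}
Let $h,\eps>0$. There are $\eta_0,\lambda_0,L_1>0$ such that for
$0<\lambda\le\lambda_0$, $L\ge L_1$ and $M\in\cM_L$
\begin{equation}\label{upper}
 \frac1{2|\T_M|}\log\det\big(D_M(a)^*D_M(a)+\eta^2\big)\le F(a)+\eps
\end{equation}
for $a\in\{0,\pm h\}$, $0\le\eta\le\eta_0$ and all realisations and twists, and
\begin{equation}\label{lower}
 \frac1{|\T_M|}\,\E\big[\log|\det D_M|\big]\ge F(0)-\eps .
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda=0$ and $\eta>0$, the left-hand side of \eqref{upper} is a Riemann sum of
a continuous function, whose integral decreases to $F(a)$ as $\eta\downarrow0$. We
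choose first $\eta_0$ and then $L_1$ so that \eqref{upper} holds with $\eps/2$ for
$\lambda=0$ and $\eta=\eta_0$. The disorder changes the left-hand side by at most
$C|\lambda|/\eta_0^2$. With monotonicity in $\eta$, this proves \eqref{upper}, even
for all small \emph{complex} $\lambda$.

Let $u(\lambda)$ be the left-hand side of \eqref{lower}, for $\lambda\in\C$. The
average over the twist gives $u(0)=F(0)$. Moreover $u$ is subharmonic, being an
average of subharmonic functions that are locally uniformly bounded above. We first
compare nearby real values. For $0<\sigma\le1$ let
\[
 \varrho(\sigma):=\sup_{1\le\kappa\le1+\sigma}\ \sup_{c\in\C}
 \big|\E[\log|\kappa\omega-c|]-\E[\log|\omega-c|]\big|,
\]
where $\omega$ has the law of $\omega_{y,k}$. The function
$c\mapsto\E[\log|\omega-c|]$ is continuous and equals $\log|c|+o(1)$ at infinity.
Hence $\varrho(\sigma)\to0$ as $\sigma\downarrow0$. In each variable
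$\lambda\omega_{y,k}$ the determinant is a polynomial of degree at most $N$. We
factorise it and change the coupling constant in one variable at a time. This gives
\begin{equation}\label{scale}
 u(\lambda)\ge u(\lambda')-mN\varrho(\sigma)
 \qquad\text{for }0<\lambda\le\lambda'\le(1+\sigma)\lambda .
\end{equation}
Fix $\sigma$ with $mN\varrho(\sigma)\le\eps/2$.

Next, the mean of a superharmonic function $v\ge0$ on the unit disc over the segment
$[1/4,(1+\sigma)/4]$ is at most $C_\sigma v(0)$. By the Riesz decomposition
\cite[Sect.~4.5]{Ra}, it suffices to check this for positive harmonic functions and
for the Green functions $z\mapsto\log|(1-\bar\zeta z)/(z-\zeta)|$. For the former,
and for the latter with $|\zeta|>3/4$, it is Harnack's inequality. For
$|\zeta|\le3/4$ the mean is bounded uniformly in $\zeta$, while the value at $0$ is
at least $\log(4/3)$.

Put $\eps':=\eps/(2C_\sigma)$. By the complex version of \eqref{upper}, we can
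decrease $\lambda_0$ and increase $L_1$ so that $u\le F(0)+\eps'$ on the disc of
radius $4\lambda_0$. For $0<\lambda\le\lambda_0$ we apply the last paragraph to
$v(z):=F(0)+\eps'-u(4\lambda z)$, which has $v(0)=\eps'$. We obtain
$\lambda'\in[\lambda,(1+\sigma)\lambda]$ with $u(\lambda')\ge F(0)-\eps/2$. Now
\eqref{lower} follows from \eqref{scale}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weak}]
Let $\kappa:=3^{-d}\dist(\nu^0,\Z)>0$. Choose first $h$ and then $\eps$ so small that
\begin{equation}\label{slopes}
 \Big[\frac{F(0)-F(-h)-5\eps}h,\ \frac{F(h)-F(0)+5\eps}h\Big]
 \subset[\nu^0-\kappa,\nu^0+\kappa].
\end{equation}
Take $\eta_0,\lambda_0$ and $L_1\ge L_0$ from Lemma~\ref{l:det}, and
$\gamma:=\gamma_1$. By \eqref{lower}, $D_M$ is almost surely invertible. By
\eqref{Feta} and \eqref{lower}, $F_\eta(0)\ge F(0)-\eps$ for all $\eta>0$, so
\eqref{log} holds.

\textsc{Part (i).} Suppose that \eqref{small} holds for some $L\ge L_1$ and all
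$M\in\cM_L$. For such $M$, let $f(a)$ be the mean of
$|\T_M|^{-1}\log|\det D_M(a)|$ over $\theta_1$ alone. The determinant is a Laurent
polynomial in $e^{La+i\theta_1}$. So $f$ is convex, and Jensen's formula and
Theorem~\ref{t:loc}(ii) show that, on the event in \eqref{nonrandom},
\[
 f'(0)=\frac{\bar n(M)}{M_2\cdots M_d}.
\]
By Lemma~\ref{l:det}, the random variable $F(0)+\eps-f(0)$ is non-negative with mean
at most $2\eps$. Hence $f(0)\ge F(0)-4\eps$ with probability at least $3/5$. This
event meets the one in \eqref{nonrandom}. Since $f(\pm h)\le F(\pm h)+\eps$,
convexity and \eqref{slopes} give
\begin{equation}\label{close}
 |\bar n(M)-\nu^0M_2\cdots M_d|\le\kappa\,M_2\cdots M_d .
\end{equation}
By Theorem~\ref{t:quant}(ii), $\bar n$ is a polynomial of degree at most one in each
of $M_2,\dots,M_d$. The coefficient $n_*$ of $M_2\cdots M_d$ is its mixed difference
with unit steps, and so is an integer. The mixed difference with steps $L$, taken
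over the corners $\{L,2L\}^{d-1}$, equals $n_*L^{d-1}$. Thus \eqref{close} implies
$|n_*-\nu^0|\le3^{d-1}\kappa<\dist(\nu^0,\Z)$, a contradiction.

\textsc{Part (ii)} follows from Part (i) and Lemma~\ref{l:fm}.

\textsc{Part (iii).} Suppose that $d=2$ and that (DL) holds. By the Cauchy--Binet
formula, $\det(D_M(a)^*D_M(a)+\eta^2)$ is a sum of squared moduli of entire functions
of $a$. Its logarithm is therefore subharmonic. The expectation of the logarithm does
not depend on $\im a$, which can be absorbed in the twist. Hence it is convex in
$\re a$, and $F_\eta$ is convex by \eqref{Feta}. Lemma~\ref{l:det} and
\eqref{slopes} give
\begin{equation}\label{Fprime}
 |F'_\eta(0)-\nu^0|\le\kappa\qquad\text{for }0<\eta\le\eta_0 .
\end{equation}

Let $X$ be multiplication by $x_1$ and $Z:=(D^*D)^{1/2}=U^*D$. By \eqref{d1}, the
kernels of $[X,U]$ and $[X,Z]$ decay rapidly in mean square, and
$[X,D]=[X,U]Z+U[X,Z]$. As $[X,Z]$ is skew-adjoint, the second summand does not
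contribute to the real part in
\[
 F'_\eta(0)=\re\cT\big((Z^2+\eta^2)^{-1}ZU^*[X,D]\big)
 =\re\cT\big(Z^2(Z^2+\eta^2)^{-1}\,U^*[X,U]\big).
\]
Since $\ker Z=\{0\}$, the Cauchy--Schwarz inequality for $\cT$ shows that this tends
to $\cT(U^*[X,U])=\nu_1$ as $\eta\downarrow0$. By \eqref{Fprime}, $\nu_1\notin\Z$.
This contradicts Theorem~\ref{t:2d}.
\end{proof}

\section{Proofs of the results in Section \ref{s:sym}}

\begin{proof}[Proof of Theorem \ref{t:sym}]
Let $c_0:=\inf_c\E[\log|t-c|]$ and fix $\delta\in\Delta$. The determinant of $D_M$ is
affine in each $t_\delta(y)$, and the coefficient of $\prod_yt_\delta(y)$ has modulus
one. We integrate these variables one after the other, using
$\E[\log|\alpha t+\beta|]\ge\log|\alpha|+c_0$. This gives
$\E[\log|\det D_M|]\ge c_0|\T_M|$. So $D_M$ is almost surely invertible, and
\eqref{log} follows from \eqref{Feta}.

Let $M=(L,\dots,L)$, and consider the vector of fluxes
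$\mathbf W:=L^{-1}\sum_{y,\delta}\delta\,q_M(y,\delta)$. Relabel the columns of $D_M$
by $y\mapsto Ay$ and the rows by $x\mapsto Ax+b$. A step $\delta$ becomes the step
$A\delta+b$. The twist becomes $(A^{\mathsf T})^{-1}\theta$, which is again uniform
modulo $2\pi$, and the whole matrix acquires a constant phase, which does not affect
$q_M$. By (S1) and (S2), the flux vector $\mathbf W'$ of the relabelled matrix has
the same law as $\mathbf W$. Since $\sum_\delta q_M(y,\delta)=1$,
\[
 \mathbf W'=A\mathbf W+L^{d-1}b .
\]

Suppose that \eqref{small} holds. We apply Theorems~\ref{t:loc}(ii)
and~\ref{t:quant}(i) in each coordinate direction. They give $\mathbf n\in\Z^d$ such
that $|\mathbf W-\mathbf n|\le C\gamma$ with probability at least $4/7$. The same is
true for $\mathbf W'$, so both estimates hold together with positive probability. If
$\gamma$ is small enough, depending also on $A$, then
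$\mathbf n=A\mathbf n+L^{d-1}b$. This means $\mathbf n=L^{d-1}\nu^*$, which is
impossible for admissible $L$. Hence \eqref{large} holds, and (FM) fails by
Lemma~\ref{l:fm}.

Finally let $d=2$ and suppose that (DL) holds. The same relabelling of $\Z^2$
preserves the law of $D$ and relabels $U$ in the same way. Thus
$\E[|U(Ax+b,0)|^2]=\E[|U(x,0)|^2]$. These numbers sum to one, so the vector
$(\nu_1,\nu_2)$ is fixed by $x\mapsto Ax+b$. It equals $\nu^*\notin\Z^2$, contrary to
Theorem~\ref{t:2d}.
\end{proof}

\appendix

\section{From fractional moments to tori}

This appendix transfers (FM) to finite volume. No Wegner estimate is used.

\begin{lemma}\label{l:fm}
Assume \eqref{log} and \textup{(FM)}. Then
$\max_{M\in\cM_L}\PP[\Gamma_M\ge\gamma]\to0$ as $L\to\infty$, for every $\gamma>0$.
\end{lemma}

\begin{proof}
Let $\eta$ run through a null sequence along which the sum in (FM) is bounded. For
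$y\in\T_M$, take a realisation on $\Z^d$ which agrees with the one on the torus within
distance $L/3$ of $y$. Let $\varphi_y$ be the indicator function of the cube of radius
$L/40$ about $y$. In a gauge without phases near this cube, define the column $y$ of a
matrix $R$ on $\T_M$ to be the column $y$ of $\varphi_yG_\eta$. Then $D_MR=1-B$, where
the column $y$ of $B$ is that of
\[
 \varphi_y\,\eta^2(DD^*+\eta^2)^{-1}+[\varphi_y,D]\,G_\eta .
\]
The entries of the first term are bounded, and they vanish almost surely as
$\eta\downarrow0$ because $\ker D^*=\{0\}$. The second term involves $G_\eta(x,y)$ only
for $|x-y|\ge L/40-r$.

The norm $\|B\|_\Sigma:=\sum_{x,y}|B(x,y)|$ is submultiplicative and dominates
$\|B\|_2$. If $\eta$ is small enough, depending on $L$, then (FM) gives
\[
 \E\big[\|R\|_\Sigma^s\big]\le CL^d,\qquad\E\big[\|B\|_\Sigma^s\big]\le CL^{-d}.
\]
For $T\ge1$ we therefore have $\|R\|_\Sigma^s\le TL^d$ and
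$\|B\|_\Sigma^s\le TL^{-d}$ with probability at least $1-C/T$. On this event, and for
large $L$, the matrix $D_M$ is invertible and $G_M=R+RB(1-B)^{-1}$. As $R$ does not
contribute to \eqref{Gamma}, we get $\Gamma_M\le4T^{4/s}L^{-2}$. Let first
$L\to\infty$ and then $T\to\infty$.
\end{proof}

\section{A deterministic estimate for almost idempotent matrices}

The following bound does not involve the norm of $\Pi$. This matters in
Theorem~\ref{t:loc}, where the Green function at short distances is not controlled.

\begin{lemma}\label{l:idem}
Let $\Pi$ be a square matrix with eigenvalues $\alpha_i$, repeated according to
algebraic multiplicity. Then
\[
 \big|\Tr\Pi-\#\{i:\re\alpha_i>1/2\}\big|\le2\|\Pi^2-\Pi\|_1 .
\]
If $\|\Pi^2-\Pi\|_1<1/4$, no eigenvalue has real part $1/2$.
\end{lemma}

\begin{proof}
The sum of the moduli of the eigenvalues of a matrix is at most its trace norm
\cite[Thm.~1.15]{Si}. Hence $\sum_i|\alpha_i||1-\alpha_i|\le\|\Pi^2-\Pi\|_1$. The
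larger of $|\alpha|$ and $|1-\alpha|$ is at least $1/2$, so the distance from $\alpha$
to the nearer of $0$ and $1$ is at most $2|\alpha||1-\alpha|$. If $\re\alpha=1/2$, then
$|\alpha||1-\alpha|\ge1/4$.
\end{proof}

\end{document}
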